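\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}
\newcommand{\FF}{\mathcal F}
\newcommand{\MM}{\mathcal M}
\newcommand{\EE}{\mathcal E}
\newcommand{\N}{\nabla}
\newcommand{\eps}{\epsilon}
\newcommand{\bs}{\bar\sigma}
\DeclareMathOperator{\Rc}{Rc}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\title[The $L^2$ flow through singularities]{Long time existence through singularities for the $L^2$ flow on three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

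\begin{abstract}
We show that the gradient flow of $\int|\Rm|^2$, started from any metric on any closed three-manifold, can be continued through its singularities for all time. The solution is a smooth spacetime on which the equation holds exactly. Singularities, if there are any, remove no volume and no energy. As $t\to\infty$ the rescaled solution subconverges to a complete critical metric of finite volume and bounded curvature, and the rest of the manifold carries an $F$-structure. The main estimate bounds $\int|\Rm|^4$ by the energy and its gradient, with a universal constant and no noncollapsing hypothesis.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Background}

For a metric $g$ on a closed manifold $M^n$, let $\FF(g)=\int_M|\Rm|^2\,dV$. The \emph{$L^2$ flow}
\begin{equation}\label{flow}
\partial_t g=-\grad\FF
\end{equation}
is a fourth-order analogue of the Yang--Mills flow. Its purpose is to deform an arbitrary metric to a critical one. Solutions exist for a short time \cite{S1}, and they persist while the curvature is bounded \cite{S3}.

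Dimensions two and three are subcritical for scaling, and there the Yang--Mills flow exists for all time and converges \cite{Rade}. Streets conjectured long time existence of \eqref{flow} in these dimensions \cite{S4}. He proved it on surfaces \cite{S2}, and on three-manifolds under symmetry or smallness hypotheses \cite{S4}. For general three-dimensional data he showed that every singular point is approached by arbitrarily collapsed points \cite[Theorem 1.6]{S5}.

Collapse is the whole difficulty, since a region of very small volume can have large curvature at little cost in energy. The results above leave open whether the flow can be continued past a singular time, and whether volume or energy disappears into the collapsed region. Likewise, the description of the limit as $t\to\infty$ in \cite[Theorem 1.16]{S3} assumes both long time existence and a uniform curvature bound. We settle these questions in dimension three for arbitrary initial data.

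\subsection{Statement of the existence theorem}

We use the notion of solution which Kleiner and Lott \cite{KL} introduced for Ricci flow.

\begin{defn}
An \emph{$L^2$ flow spacetime} is a four-manifold $\MM$ with a submersion $t:\MM\to[0,\infty)$, a vector field $\partial_t$ with $\partial_t t=1$, and a smooth metric $g$ on $\ker dt$ such that $\mathcal L_{\partial_t}g=-\grad\FF$. The slices $M_t$ may be incomplete or disconnected, and $\partial\MM=M_0$. We write $\FF(t)$ and $V(t)$ for the energy and volume of $M_t$. Integral curves of $\partial_t$ are called \emph{worldlines}.
\end{defn}

\begin{defn}
A three-manifold $N$ is a \emph{core} of $M$ if there is a compact set $K\subset N$ with the following property. Every precompact open set containing $K$ embeds in $M$, in such a way that the complement of the image of $K$ lies in an open set with an $F$-structure of positive rank.
\end{defn}

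\begin{thm}\label{main}
Let $(M^3,g_0)$ be closed, and let $[0,T)$ be the maximal interval of the smooth $L^2$ flow starting at $g_0$. There is an $L^2$ flow spacetime $\MM$, equal to the smooth solution over $[0,T)$, with the following properties.
\begin{enumerate}
\item For every $t\geq0$,
\[
\FF(t)=\FF(0)-\int_0^t\!\int_{M_\tau}|\grad\FF|^2\,dV\,d\tau,\qquad V(t)=V(0)+\frac14\int_0^t\FF(\tau)\,d\tau .
\]
\item For all small $s>0$ and all $\tau<\infty$, the set of points $p$ with $t(p)\leq\tau$ and $\Vol B_s(p)\geq s^3$ is precompact in $\MM$.
\item For all $k\geq0$ and $\tau<\infty$, $\int_0^\tau\int_{M_t}|\N^k\Rm|^{8/(2+k)}\,dV\,dt<\infty$.
\item Every slice $M_t$ is a core of $M$.
\end{enumerate}
\end{thm}

The identities in (1) are exactly those of a smooth solution on a closed manifold. Property (2) says that one can leave $\MM$ in finite time only through collapsed regions. By following worldlines backward from $M_T$ we obtain a statement about the smooth flow.

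\begin{cor}
If $T<\infty$, then as $t\to T$ the metrics $g_t$ converge smoothly on an open set $\Omega\subset M$ to a metric $g_T$, and
\[
\Vol(\Omega,g_T)=\lim_{t\to T}\Vol(M,g_t),\qquad \FF(\Omega,g_T)=\lim_{t\to T}\FF(M,g_t).
\]
\end{cor}

\begin{rmk}
Theorem \ref{main} proves the long time existence conjecture in a generalized sense. We do not prove that $T=\infty$, so the conjecture as originally stated remains open. Nor do we prove that the continuation past $T$ is unique.
\end{rmk}

\subsection{Statement of the convergence theorem}

We say that $(N_j,g_j)$ \emph{converges on thick parts} to $(N,g)$ if there are an exhaustion $U_j$ of $N$ and embeddings $\Psi_j:U_j\to N_j$ with two properties. First, $\Psi_j^*g_j\to g$ smoothly on compact sets. Second, for every small $s>0$ there is a compact $K\subset N$ such that $\Psi_j(K)\supset\{x:\Vol B_s(x)\geq s^3\}$ for large $j$. The limit may be disconnected or empty.

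\begin{thm}\label{conv}
Let $\MM$ be the spacetime constructed for Theorem \ref{main}, and let $t_j\to\infty$. A subsequence of $(M_{t_j},t_j^{-1/2}g)$ converges on thick parts to a complete manifold $(N,g_\infty)$ of finite volume and bounded curvature, with
\[
\grad\FF(g_\infty)=-\tfrac12 g_\infty .
\]
Moreover $N$ is a core of $M$. In particular $N$ is nonempty if $M$ is orientable and is not a graph manifold.
\end{thm}

\begin{rmk}
The limit is critical for the scale-invariant functional $\Vol^{1/3}\FF$. Anderson \cite{An1} obtained a decomposition of this kind from suitable minimizing sequences. Theorem \ref{conv} produces one by the flow, from every initial metric.
\end{rmk}

\subsection{The main tool}

Both theorems rest on an inequality for a single metric. It involves no Sobolev constant, injectivity radius, volume or diameter.

\begin{thm}\label{coerc0}
(cf.\ Theorem \ref{coerc}) There is a constant $C$ such that every closed Riemannian three-manifold satisfies
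\[
\int|\Rm|^4\leq C\Big(\int|\grad\FF|^2+\FF^5\Big).
\]
\end{thm}

Its closest precursor is Anderson's theorem that complete critical metrics of $\int|\Rc|^2$ with nonnegative scalar curvature are flat \cite{An2}. Like Anderson, we rely on the trace of the gradient. We combine it with the Bochner--Gauss--Bonnet formula for level sets of harmonic functions, as used by Stern \cite{Stern} and Munteanu--Wang \cite{MW}. The Euler characteristic term in that formula is usually controlled by a topological hypothesis. Here the smallness of the volume controls it, so that collapse works in our favor.

The paper is organized as follows. Section \ref{prelim} collects comparison and smoothing lemmas. In \S\ref{constr} we construct $\MM$, and in \S\ref{coersec} we prove Theorem \ref{coerc0}. Section \ref{noloss} shows that no volume or energy is lost. We finish the proofs in \S\ref{final}.

\section{Preliminaries}\label{prelim}
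\subsection{Definitions and notation}

Riemannian manifolds are three-dimensional and without boundary. They need not be complete or connected. Constants $C,c>0$ may change from line to line, and we omit volume forms. With $R$ the scalar curvature and $R_-=\max\{-R,0\}$, one has $R^2/3\leq|\Rm|^2\leq4|\Rc|^2$ and, by \cite[Chapter 4.H]{Besse},
\begin{equation}\label{grad}
\grad\FF=-4\Delta\Rc+2\N^2R+\Rm*\Rm,\qquad \Delta R=-\tfrac14|\Rm|^2-\tfrac12\tr\grad\FF .
\end{equation}
As in \cite{S5} we put $f_k=\sum_{j\leq k}|\N^j\Rm|^{2/(2+j)}$. The distance to the metric boundary and the curvature radius are the $1$-Lipschitz functions
\[
b(x)=\sup\{r: B_r(x)\text{ is precompact}\},\qquad
\sigma(x)=\sup\{r<b(x):|\Rm|\leq r^{-2}\text{ on }B_r(x)\},
\]
with values in $(0,\infty]$. For a set $Z$ let $Z_s=\{d(\cdot,Z)<s\}$ and $Z_s^+=Z_s\cup\{b<s\}$.

\begin{defn}
A manifold is \emph{admissible} if its volume and energy are finite and $\Vol\{b<s\}=o(s^3)$ as $s\to0$.
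\end{defn}

\subsection{Riemannian geometry lemmas}

\begin{lemma}\label{pick}
Let $f\geq0$ be continuous, $f(x)=r^{-2}$, and $b(x)>2Lr$. Then there are $\rho\leq r$ and $y$ with $B_{L\rho}(y)\subset B_{2Lr}(x)$, $f(y)=\rho^{-2}$, and $f\leq4\rho^{-2}$ on $B_{L\rho}(y)$.
\end{lemma}
\begin{proof}
Start at $x$, and move to a point violating the last inequality as long as there is one. Each move at least halves $\rho$. The points stay in a compact set, so the process stops.
\end{proof}

\begin{lemma}\label{tube}
If $N$ is admissible, $Z\subset N$ and $0<r\leq s$, then
\[
\Big(\frac{\Vol Z_s^+}{s^3}\Big)^{1/4}\leq\Big(\frac{\Vol Z_r}{r^3}\Big)^{1/4}+C\Big(s\int_{Z_s^+}|\Rm|^2\Big)^{1/4}.
\]
\end{lemma}
\begin{proof}
For a point in a complete manifold this is \cite[Theorem 1.1]{PW} with $p=2$. The proof there integrates a Riccati inequality over a star-shaped set in polar coordinates. For finite $Z$ it therefore applies to the set of points whose distance to $Z$ is realized by a geodesic.

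In general let $Z'=Z\cup\{b\leq a\}$ with $a>0$. Then $d(x,Z')<b(x)$ for all $x$. Exhausting a dense subset of $Z'$ by finite sets gives the inequality for $Z'_s$ and $Z'_r$. Letting $a\to0$ gives the claim with $Z_r^+$ in place of $Z_r$. Now take $Z=\emptyset$ and let the inner radius tend to zero. By admissibility, $\Vol\{b<r\}\leq Cr^4\int_{\{b<r\}}|\Rm|^2$ for all $r$. So $Z_r^+$ may be replaced by $Z_r$.
\end{proof}

\begin{lemma}\label{noncoll}
For $L\geq1$ there are $\eps(L),c(L)>0$ such that the following hold on any closed manifold, for all $y\in B_{Lr}(x)$.
\begin{enumerate}
\item If $\Vol B_r(x)\geq vr^3$ and $r\FF\leq\eps v$, then $\Vol B_s(y)\geq cvs^3$ for $s\leq Lr$.
\item If $\Vol B_r(x)\geq r^3/L$ and $r\FF\leq\eps$, then $\Vol B_s(y)\geq s^3$ for $s\leq cr$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), apply Lemma \ref{tube} to $\{y\}$ with radii $s$ and $2Lr$. For (2) we combine (1) with the harmonic radius estimate \cite[\S3]{An1}, \cite[Theorem 5.4]{Pe}. It states that if $r\FF\leq1$ and $\Vol B_s(z)\geq vs^3$ for all $z\in B_r(y)$ and $s\leq r$, then $B_{c(v)r}(y)$ lies in a chart where the metric is $1.1$-bilipschitz to the Euclidean one.
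\end{proof}

We also use the estimate of Cheeger--Gromov--Taylor \cite[\S4]{CGT}:
\begin{equation}\label{cgt}
\inj(x)\geq cr^{-2}\Vol B_r(x)\qquad\text{for } r\leq\sigma(x).
\end{equation}

\begin{lemma}\label{interp}
Suppose $f_{k+1}\leq r^{-2}$ on a precompact ball $B_r(x)$. For some $a=a(k)\in(0,1)$,
\[
r^2f_k(x)\leq C_k\Big(r^2\sup_{B_{r/2}(x)}|\Rm|\Big)^{5a}.
\]
If also $\Vol B_r(x)\geq vr^3$, then $r^2f_k(x)\leq C(k,v)(r\FF)^a$.
\end{lemma}
\begin{proof}
Scale so that $r=1$. Apply Landau's interpolation inequality along geodesics successively to $\Rm,\N\Rm,\dots$. This gives the first claim. If $m$ denotes the supremum, then $|\Rm|\geq m/2$ on a ball of radius $cm$. Hence $\FF\geq c(v)m^5$.
\end{proof}

\subsection{$L^2$ flow background}

The next two lemmas do not require noncollapsing. The reason is that, under a curvature bound, a ball has a uniform Sobolev inequality for the measure normalized to have mass one \cite{SC}.

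\begin{lemma}\label{smooth}
(cf.\ \cite[\S4]{S5}) Let $B=B_r(x)$ be precompact in the metric $g_t$. Suppose that \eqref{flow} holds on $B\times[t-\beta r^4,t]$, with $f_3\leq r^{-2}$ there. Then $f_k\leq C(k,\beta)r^{-2}$ on $B_{r/2}(x)$ at time $t$.
\end{lemma}
\begin{proof}
Scale so that $r=1$. The local integral estimates of \cite[Theorem 4.4]{S3}, applied on smaller balls, give $\int_{B_{3/4}}|\N^m\Rm|^2\leq C_m\Vol B$ for all $m$. The normalized Sobolev inequality turns these into pointwise bounds.
\end{proof}

Call $y$ a \emph{peak of scale $r$} if $|\Rm|(y)=r^{-2}$, the ball $B_r(y)$ is precompact, and $|\Rm|\leq4r^{-2}$ on it. Then $r/2\leq\sigma\leq2r$ on $B_{r/2}(y)$.

\begin{lemma}\label{peak}
At a peak $y$ of scale $r$,
\[
\Vol B_{r/4}(y)\leq C\int_{B_{r/4}(y)}\big(r^4|\Rm|^2+r^8|\grad\FF|^2\big).
\]
\end{lemma}
\begin{proof}
Scale so that $r=1$. Let $m^2$ be the average of $|\Rm|^2+|\grad\FF|^2$ on $B_{1/4}(y)$. By \eqref{grad} and the integrated Bochner formula, the average of $|\N^2R|^2$ on $B_{1/8}(y)$ is at most $Cm^2$. Also $\Delta|\Rc|\geq-C(|\N^2R|+|\grad\FF|+|\Rm|)$. Since $2>3/2$, Moser iteration gives $1\leq2|\Rc|(y)\leq Cm$.
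\end{proof}

\section{Construction of the spacetime}\label{constr}

We approximate \eqref{flow} by $\partial_tg=-\chi\grad\FF$. The factor $\chi\in(0,1]$ slows the flow wherever the manifold is collapsed at a small scale $\delta$. Multiplying a flow by a cutoff is an idea from Yang's local Ricci flow \cite{Yang}. Here it keeps the energy monotone and prevents singularities. We then prove estimates independent of $\delta$ and let $\delta\to0$.

\subsection{The volume scale}

Fix $E>0$ with $E\geq\FF(g_0)$, and put $r_0=\eps(64)/(2E)$, with $\eps$ from Lemma \ref{noncoll}. For a metric on $M$ of energy at most $E$, define
\[
\nu(x)=\max\{r\leq r_0:\Vol B_r(x)\geq r^3\}.
\]

\begin{lemma}\label{nu}
We have $\Vol B_s(x)\geq s^3$ for $s\leq c\nu(x)$. If $g'$ has energy at most $E$ and is $2$-bilipschitz to $g$ on $B=B_{\nu(x)}(x)$, then $\nu_{g'}\geq c\nu_g(x)$ on $B$.
\end{lemma}
\begin{proof}
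The $g'$-ball of radius $2\nu(x)$ about $x$ contains $B$, so its volume is at least $(2\nu(x))^3/64$. Apply Lemma \ref{noncoll}(2). The first claim is the case $g'=g$.
\end{proof}

\subsection{The slowed flow}

\begin{lemma}\label{step}
Given $c_0>0$ there are $h,C>0$ as follows. Let $(M,g)$ be closed, and let $\ell:M\to(0,\delta]$ be $1$-Lipschitz, with $f_{10}\leq\ell^{-2}$ and $\inj\geq c_0\ell$. Then there are a smooth $\chi:M\to(0,1]$, vector fields $Y_t$, and a smooth solution of
\[
\partial_t\tilde g=-\chi\grad\FF(\tilde g)+\mathcal L_{Y}\tilde g,\qquad\tilde g_0=g,\qquad 0\leq t\leq h\delta^4 .
\]
We have $\chi(x)=1$ whenever $\ell=\delta$ on $B_\delta(x)$. Each $\tilde g_t$ is $2$-bilipschitz to $g$ and has $f_5\leq C\ell^{-2}$. At the final time $f_{11}\leq C\ell^{-2}$.
\end{lemma}
\begin{proof}
Mollify $\ell$ in normal coordinates at scale $c\ell$, using a partition of unity. This gives $\rho_0\leq\delta$, comparable to $\ell$, with $|\N^j\rho_0|\leq C\ell^{1-j}$ for $j\leq11$. The metric $\rho_0^{-2}g$ has $f_9\leq C$ and $\inj\geq c$. Let $\gamma_0$ be the result of running its Ricci flow for a short uniform time. By Shi's estimates \cite{Shi}, $\gamma_0$ has uniformly bounded geometry of all orders, and $\rho_0^{-2}g$ is uniformly equivalent to $\gamma_0$ and bounded in $C^8(\gamma_0)$. Mollify $\rho_0$ with respect to $\gamma_0$. We obtain $\rho\leq\delta$, comparable to $\ell$, with $d\log\rho$ bounded in every $C^k(\gamma_0)$. If both mollifications are made at small enough scales, then $\rho(x)=\delta$ whenever $\ell=\delta$ on $B_\delta(x)$.

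Put $\chi=(\rho/\delta)^4$ and $Y=\chi(-2\Delta W+\N R)$. Here $W^k=\tilde g^{ij}(\Gamma(\tilde g)-\Gamma(\rho^2\gamma_0))^k_{ij}$ is the DeTurck field. By \eqref{grad}, the linearized equation has principal part $-2\chi\Delta^2$. In terms of $\gamma=\rho^{-2}\tilde g$, $\tau=t/\delta^4$, and the connection $D$ of $\gamma_0$, the equation becomes
\[
\partial_\tau\gamma=-2\gamma^{ij}\gamma^{kl}D_iD_jD_kD_l\gamma+Q(x,\gamma,D\gamma,D^2\gamma,D^3\gamma).
\]
The coefficients of $Q$ are bounded with all derivatives, uniformly in $g$, $\ell$ and $\delta$. This system is strongly parabolic. Schauder theory \cite{Ei}, in uniform charts for $\gamma_0$, gives a solution for a uniform time $h$ which is bounded in $C^7$ and is $C^0$-close to its initial value. Interior estimates bound all its derivatives at time $h$.
\end{proof}

Given a metric $g$ of energy at most $E$ and a small $\delta$, set
\[
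\ell_g(x)=\inf_y\big(\min\{\nu(y),\delta\}+d(x,y)\big).
\]
By Lemma \ref{nu}, $\ell_g$ is comparable to $\min\{\nu,\delta\}$, and it equals $\delta$ on $B_\delta(x)$ if $\nu(x)\geq C\delta$. Suppose that
\begin{equation}\label{ind}
f_{10}\leq\ell_g^{-2}.
\end{equation}
This holds for $g_0$ if $\delta$ is small. By \eqref{cgt}, Lemma \ref{step} applies with a universal $c_0$. The energy does not increase during the step. For the final metric $g'$, the function $\ell_{g'}$ is comparable to $\ell_g$ by Lemma \ref{nu}. So Lemma \ref{interp} gives $f_{10}\leq C(\delta E)^a\ell_{g'}^{-2}$, and $g'$ satisfies \eqref{ind} again if $\delta$ is small.

We may therefore repeat the step forever. After removing the diffeomorphisms generated by $Y$, we obtain metrics $g^\delta_t$ on $M$ for all $t\geq0$. They are continuous and piecewise smooth in $t$, and
\begin{equation}\label{slow}
\partial_tg^\delta=-\chi\grad\FF,\qquad\chi=1\text{ where }\nu\geq C\delta,\qquad f_5\leq C\min\{\nu,\delta\}^{-2}.
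\end{equation}
Since $0<\chi\leq1$, we also have
\begin{equation}\label{slowen}
\frac{d}{dt}\FF=-\int\chi|\grad\FF|^2,\qquad\Big|\frac d{dt}\Vol^{1/2}\Big|^2\leq-C\frac d{dt}\FF .
\end{equation}
For any $t_0<T$, the flow $g^\delta$ equals the smooth solution on $[0,t_0]$ once $\delta$ is small.

\subsection{Estimates independent of $\delta$}

\begin{prop}\label{interior}
Let $\varrho=\min\{\nu,t^{1/4}\}$. With universal constants, $g^\delta$ satisfies
\[
f_5\leq C\varrho^{-2},\qquad f_4\leq C(\varrho E)^a\varrho^{-2}.
\]
\end{prop}
\begin{proof}
Let $Q$ be the supremum of $\varrho^2f_5$ over a bounded interval $[0,\tau]$, and suppose that $Q$ is large. Choose $(x,t)$ with $\varrho^2f_5\geq Q/2$, and put $\lambda=f_5(x,t)$. By \eqref{slow}, $\nu(x,t)\geq cQ^{1/2}\delta$. Let $B$ be the $g^\delta_t$-ball of radius $\nu(x,t)$ about $x$, and go backward in time, not past $t/2$. While the metric on $B$ is $2$-bilipschitz to $g^\delta_t$, Lemma \ref{nu} gives $\nu\geq c\nu(x,t)$ on $B$. Hence $\chi=1$ and $f_5\leq C\lambda$ there. Since $|\partial_tg|\leq Cf_2^2$, this persists for a time $c\lambda^{-2}$.

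Lemma \ref{smooth} now gives $f_6\leq C\lambda$ on a ball of radius $c\lambda^{-1/2}$ about $x$. By Lemma \ref{interp}, $\lambda\leq C(\lambda^{-1/2}E)^a\lambda\leq CQ^{-a/2}\lambda$. This bounds $Q$. The second estimate follows from the first by Lemmas \ref{nu} and \ref{interp}.
\end{proof}

Since $g^\delta$ is the smooth solution near $t=0$, there is $C_0$, depending only on $g_0$ and $E$, with
\begin{equation}\label{gain}
f_4\leq C_0\nu^{a-2}\qquad\text{on }M\times[0,\infty).
\end{equation}

\subsection{The limit}

Fix $s>0$ and let $\delta\ll s$. Consider a point with $\nu\geq s$ and $s\leq t\leq1/s$. By Proposition \ref{interior} and the continuity argument in its proof, it has a spacetime neighborhood of definite size on which $\chi=1$. There the metric $g^\delta_t+dt^2$ has bounded geometry of all orders, by Lemma \ref{smooth} and \eqref{cgt}. The volume bound from \eqref{slowen} limits the number of disjoint such neighborhoods.

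Cheeger--Gromov compactness and a diagonal argument now give $\delta_i\to0$ and an $L^2$ flow spacetime $\MM$. They also give time-preserving embeddings $\Psi_i$ of an exhaustion of $\MM$ into $M\times[0,\infty)$, under which the metrics and the fields $\partial_t$ converge smoothly. For each $s$ there is a compact subset of $\MM$ whose image contains $\{\nu\geq s,\ t\leq1/s\}$ for large $i$. In particular $(M,g_t^{\delta_i})$ converges on thick parts to $M_t$. Over $[0,T)$ the spacetime is the smooth solution. By Fatou's lemma $V$ is locally bounded, and
\begin{equation}\label{fatou}
\FF(t)\leq\limsup_i\FF(g_t^{\delta_i})\leq\FF(0)-\int_0^t\!\int_{M_\tau}|\grad\FF|^2 .
\end{equation}

\begin{lemma}\label{adm}
If closed manifolds of bounded volume and of energy at most $E$ converge on thick parts to $N$, then $N$ is admissible.
\end{lemma}
\begin{proof}
Let $K\subset\{b<s\}$ be compact. Cover it by balls $B_s(x_1),\dots,B_s(x_m)$ with $x_j\in K$. Given $L$, choose $r\leq s$ with $rE\leq\eps(L)$. By Lemma \ref{noncoll}(2) there is a compact $K'\subset N$ such that, for each $y\notin K'$, we have $\Vol B_r(\Psi_i(y))<r^3/L$ for large $i$. As $B_s(x_j)$ is not precompact, it contains a point $y_j\notin K'$. Apply Lemma \ref{tube} to $\{\Psi_i(y_j)\}_j$ with radii $r$ and $3s$. This gives $\Vol K\leq Cms^3/L+CEs^4$. Letting $L\to\infty$ we find $\Vol\{b<s\}\leq CEs^4$.
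\end{proof}

\section{Coercivity without noncollapsing}\label{coersec}

In this section $N$ is admissible and $\grad\FF\in L^2(N)$. We prove the following stronger form of Theorem \ref{coerc0}.

\begin{thm}\label{coerc}
With a universal constant, $\int_N\sigma^{-8}\leq C\big(\int_N|\grad\FF|^2+\FF^5\big)$.
\end{thm}

There are two ingredients. The first is that the volume of $\{\sigma\leq s\}$ is controlled by the energy near it. The second is that this energy forces $\grad\FF$ to be large. Otherwise, by \eqref{grad}, $R$ would be nearly a positive superharmonic function. It would then decay no faster than a capacity potential, and this is more positive scalar curvature than a collapsed region can carry.

\subsection{The volume of the high curvature set}

\begin{lemma}\label{hardy}
For all $s>0$,
\[
\Vol\{\sigma\leq s\}\leq Cs^4\int_{\{\sigma\leq20s\}}\big(|\Rm|^2+s^3\sigma|\grad\FF|^2\big).
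\]
\end{lemma}
\begin{proof}
Call the integral $I$. If $\sigma(x)\leq s$ and $b(x)\geq7s$, then $|\Rm|>(2s)^{-2}$ somewhere in $B_{2s}(x)$. By Lemma \ref{pick}, $x$ is then within $6s$ of a peak of scale at most $2s$.

For $j\geq0$ let $A^j$ be the set of peaks with scale in $(2^{-j}s,2^{1-j}s]$, and let $r_j=2^{-j-3}s$. Apply Lemma \ref{peak} at the points of a maximal $r_j$-separated subset of $A^j$. The balls involved have bounded overlap by Bishop--Gromov, so $\Vol A^j_{r_j}\leq Cr_j^4I$. Fix $J$, and put $Y^j=A^j\cup\dots\cup A^J$ and $y_j=(r_j^{-3}\Vol Y^j_{r_j})^{1/4}$. Lemma \ref{tube} gives $y_j\leq y_{j+1}+C(r_jI)^{1/4}$, with $y_{J+1}=0$. Hence $y_0\leq C(sI)^{1/4}$. One more application gives $\Vol(Y^0)^+_{7s}\leq Cs^4I$. Let $J\to\infty$.
\end{proof}

In particular $\Vol\{\sigma\leq s\}=O(s^4)$. Choose a compact subset of $\{\sigma\geq s\}$ whose complement in $N$ has volume $O(s^4)$. By \cite[Theorem 6.33]{CC} and a covering argument, it has a cutoff function $\phi_s$ with $|\N\phi_s|^2+|\Delta\phi_s|\leq Cs^{-2}$. As $s\to0$,
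\begin{equation}\label{cut}
\phi_s\to1\text{ in measure},\qquad\N\phi_s\to0\text{ in }L^2,\qquad\Delta\phi_s\rightharpoonup0\text{ in }L^2 .
\end{equation}
These cutoffs justify all integrations by parts in this section. For example, $R\in L^2$ and $\Delta R\in L^1$, so $\int\Delta R=0$.

Next let $\psi\geq0$ be bounded, Lipschitz and nonincreasing. Its primitive $\Psi$ satisfies $\Delta\Psi(R)\leq\psi(R)\Delta R$, and $\Psi(R)\in L^2$. Thus $\int\psi(R)\Delta R\geq0$, that is,
\begin{equation}\label{kato}
\int\psi(R)|\Rm|^2\leq-2\int\psi(R)\tr\grad\FF .
\end{equation}
Taking $\psi=\min\{R_-,m\}^2$ and letting $m\to\infty$, we obtain
\begin{equation}\label{Rminus}
\int R_-^4\leq C\int|\grad\FF|^2 .
\end{equation}

\subsection{A level set estimate}

\begin{prop}\label{key}
For every $\kappa>0$ there are $\Lambda,\eps>0$ as follows. Let $Z\subset N$ be closed, with $\sigma\geq1$ on $Z_\Lambda\setminus Z$. Put $e=\int_{Z_1}|\Rm|^2$. If $\Vol Z_2\leq\kappa e$ and $e\leq\eps$, then
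\[
\int_{Z_\Lambda}\big(|\tr\grad\FF|+R_-\big)\geq\eps e .
\]
\end{prop}
\begin{proof}
Otherwise there is a sequence of examples with $\Lambda\to\infty$ and $0<e\to0$, in which the integral is $o(e)$. We suppress the index and let constants depend on $\kappa$. Comparison along geodesics leaving $Z$ gives $\Vol Z_L\leq C(L)e$ for $L\leq\Lambda-2$. So we can choose $L'\to\infty$ with $L'\leq\Lambda-2$ and $\Vol Z_{L'}\leq e\log(1/e)$.

\emph{Step 1: a harmonic function.} For $4\leq L\leq L'$ let $O_L=\{d(\cdot,N\setminus Z_L)\leq1\}$. Let $u_L:N\to[0,1]$ minimize the Dirichlet integral among functions equal to $1$ on $Z_1$ and to $0$ on $O_L$. The minimum $m_L$ is nonincreasing in $L$ and is at most $\Vol Z_2\leq\kappa e$. Also $\int|\N(u_{L-2}-u_L)|^2=m_{L-2}-m_L$. Since $u_{L-2}$ vanishes outside $Z_{L-2}$, we can choose $L$ so that $u=u_L$ satisfies
\begin{equation}\label{tail}
\int_{N\setminus Z_{L-2}}|\N u|^2=o(e).
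\end{equation}
Put $\Sigma_\lambda=\{u=\lambda\}$. Varying $u$ by functions of $u$ and using the coarea formula gives
\begin{equation}\label{flux}
\int_{\Sigma_\lambda}|\N u|=m_L\leq\kappa e\qquad\text{for almost every }\lambda\in(0,1).
\end{equation}

The distance functions from $Z$ and from $N\setminus Z_L$ have Laplacian at most $C$ where their values lie in $[1,2]$. The usual exponential barriers therefore give $1-u\leq Cd(\cdot,Z_1)$ and $u\leq Cd(\cdot,O_L)$. By the gradient estimate of Cheng and Yau \cite{CY},
\begin{equation}\label{CY}
|\N u|\leq C\ \text{ on }N,\qquad|\N u|\leq Cu\ \text{ on }Z_{L-2}\cap\{u\leq\tfrac12\}.
\end{equation}
If $I\subset(0,1)$ is compact, then $u^{-1}(I)$ is at a definite distance from $Z_1\cup O_L$. Lift by the exponential map and apply Schauder estimates in harmonic coordinates. This gives $|\N^2u|\leq C_I$ on $u^{-1}(I)$.

\emph{Step 2: the Gauss curvature of the level sets.} Where $\N u\neq0$, let $K$ be the Gauss curvature of the level set, so that $|K|\leq C(1+|\N^2u|^2|\N u|^{-2})$. We claim that for every fixed $\zeta\in C_c^\infty(0,1)$ with $\zeta\geq0$,
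\begin{equation}\label{GB}
\int\zeta(u)K|\N u|\leq o(e).
\end{equation}
The Bochner formula and the inequality $|\N|\N u||^2\leq\frac23|\N^2u|^2$ give
\[
\Delta|\N u|^{3/4}\geq\tfrac18|\N u|^{-5/4}|\N^2u|^2-C .
\]
Here and below, critical points are handled by replacing $|\N u|^2$ with $|\N u|^2+\theta$ and letting $\theta\to0$. Testing against a function of $u$ shows that $\int_{u^{-1}(I)}|\N u|^{-5/4}|\N^2u|^2\leq C_I\Vol Z_L$. With $G=\{|\N u|<e^{1/4}\}$ it follows that
\begin{equation}\label{bad}
\int_{u^{-1}(I)\cap G}|K||\N u|\leq C_Ie^{1/16}\Vol Z_L=o(e).
\end{equation}

On $\Sigma_\lambda\setminus G$, for $\lambda\in I$, we have $|K|\leq C_Ie^{-1/2}$. By \eqref{flux} this set has area at most $\kappa e^{3/4}$. Hence $\int_{\Sigma_\lambda\setminus G}|K|<\pi$ far out in the sequence. For almost every $\lambda$ the surface $\Sigma_\lambda$ is complete, with finite area and with $K\in L^1$. By Gauss--Bonnet, in Huber's form \cite{Huber} for noncompact components, $\int_{\Sigma_\lambda}K\in2\pi\mathbb Z$. If this number is positive, then at least half of it comes from $G$. So in every case
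\[
\int_{\Sigma_\lambda}K\leq2\int_{\Sigma_\lambda\cap G}|K| .
\]
Now \eqref{GB} follows from \eqref{bad} and the coarea formula.

\emph{Step 3: a lower bound for the scalar curvature.} Fix $\lambda\in(0,\frac18)$. Choose smooth probability densities $\psi_1$ supported in $(\lambda/4,\lambda/2)$, and $\psi_2\leq2/\lambda$ supported in $(\lambda,2\lambda)$. Let $\zeta$ vanish near $0$ and satisfy $\zeta''=\psi_1-\psi_2$. Then $\zeta$ is nondecreasing, and it is a constant $\zeta(1)\geq\lambda/2$ on $[2\lambda,1]$. By \eqref{grad},
\[
\int R\,\zeta''(u)|\N u|^2=\int\zeta(u)\Delta R\leq-\frac{\lambda e}{8}+o(e).
\]
Since $\int_{Z_\Lambda}R_-=o(e)$, this gives $\int_{\{\lambda<u<2\lambda\}}R_+|\N u|^2\geq c\lambda^2e-o(e)$. By \eqref{tail} and \eqref{CY},
\begin{equation}\label{Rplus}
\int_{\{\lambda<u<2\lambda\}}R_+|\N u|\geq c\lambda e-o(e).
\end{equation}

\emph{Step 4: a differential inequality.} The Bochner formula and the Gauss equation give, as in \cite{Stern,MW},
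\begin{equation}\label{stern}
\Delta|\N u|\geq\frac{|\N^2u|^2}{2|\N u|}+\Big(\frac R2-K\Big)|\N u| .
\end{equation}
Let $u_{nn}$ be the component of $\N^2u$ normal to the level set. Then $|\N^2u|^2\geq\frac32u_{nn}^2$ and $\operatorname{div}(|\N u|\N u)=|\N u|u_{nn}$. So for every smooth function $q=q(u)$,
\begin{equation}\label{lin}
\frac{|\N^2u|^2}{2|\N u|}\geq\tfrac32q\operatorname{div}(|\N u|\N u)-\tfrac34q^2|\N u|^3 .
\end{equation}

Push the measures $e^{-1}|\N u|^3dV$ and $e^{-1}R_+|\N u|\,dV$ forward by $u$ to $(0,\frac12)$. The first have uniformly bounded densities, by \eqref{flux} and \eqref{CY}. The second are locally uniformly bounded, by \eqref{stern} and \eqref{GB}. Pass to weak limits $w\,d\lambda$ and $\mu$. From \eqref{GB}, \eqref{stern} and \eqref{lin} we get, for every smooth $q$,
\begin{equation}\label{ode}
w''\geq\tfrac32qw'-\tfrac34q^2w+\tfrac12\mu
\end{equation}
as distributions. From \eqref{tail}--\eqref{CY} and \eqref{Rplus} we get $\int_\lambda^{2\lambda}w\leq C\lambda^2$ and $\mu([\lambda,2\lambda])\geq c\lambda$.

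The choice $q=0$ shows that $w$ is convex. The last two bounds then show that $w(0+)=0$ and $w>0$. Letting $q$ approximate $w'/w$ in \eqref{ode} gives $w''\geq\frac34(w')^2/w$. Thus $w^{1/4}$ is convex, and $w\leq C\lambda^4$. Therefore
\[
\tfrac c2\lambda\leq w''([\lambda,2\lambda])\leq w'(2\lambda+)\leq\frac{w(4\lambda)}{2\lambda}\leq C\lambda^3,
\]
which is false for small $\lambda$.
\end{proof}

\subsection{Proof of the coercivity estimate}

\begin{proof}[Proof of Theorem \ref{coerc}]
We may assume $\FF>0$. Put $h=|\grad\FF|^2+R_-^4$ and
\[
\EE(s)=\int_{\{\sigma\leq s\}}|\Rm|^2,\qquad H(s)=s^3\int_{\{\sigma\leq s\}}\sigma h,\qquad X=\EE+H .
\]
Lemma \ref{hardy} gives $\Vol\{\sigma\leq s\}\leq Cs^4X(20s)$. Fix $\kappa$ and $\theta>0$, and let $\Lambda,\eps$ come from Proposition \ref{key}. Put $\Lambda'=20(\Lambda+1)$. We claim that for $s\FF\leq\eps$,
\begin{equation}\label{rec}
\EE(s)\leq C\kappa^{-1}X(60s)+\theta C_\kappa X(\Lambda's)+C_{\kappa,\theta}H(\Lambda's).
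\end{equation}

Scale so that $s=1$, and take $Z=\{\sigma\leq1\}$. Then $\EE(1)\leq e\leq\eps$. If $\Vol Z_2>\kappa e$, the first term of \eqref{rec} suffices. If not, Proposition \ref{key} and Young's inequality give
\[
\eps e\leq\int_{\{\sigma\leq\Lambda+1\}}\big(|\tr\grad\FF|+R_-\big)\leq\int_{\{\sigma\leq\Lambda+1\}}\big(\theta\sigma^{-1}+\theta\sigma^{-1/3}+C_\theta\sigma h\big).
\]
A dyadic decomposition and Lemma \ref{hardy} bound the integrals of $\sigma^{-1}$ and $\sigma^{-1/3}$ by $C_\kappa X(\Lambda')$. This proves \eqref{rec}.

For $s_1>0$ the integral $J=\int_{s_1}^\infty s^{-5}\EE(s)\,ds$ is finite. The range $s\geq\eps/\FF$ contributes at most $C_\kappa\FF^5$. Also $\int_0^\infty s^{-5}H(s)\,ds\leq\int h$. Integrate \eqref{rec}, choosing first $\kappa$ large and then $\theta$ small. We get $J\leq\frac12J+C\int h+C\FF^5$. Let $s_1\to0$. Then
\[
\int\sigma^{-8}=8\int_0^\infty s^{-9}\Vol\{\sigma\leq s\}\,ds\leq C\int_0^\infty s^{-5}X(s)\,ds\leq C\int h+C\FF^5,
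\]
and \eqref{Rminus} finishes the proof.
\end{proof}

\section{No loss of volume or energy}\label{noloss}

By Lemma \ref{adm} and \eqref{fatou}, Theorem \ref{coerc} applies to almost every slice of $\MM$. Hence
\begin{equation}\label{L4}
\int_0^\tau\!\int_{M_t}|\Rm|^4\leq C(E+\tau E^5).
\end{equation}
To integrate by parts in time we need a parabolic version of this bound. The idea is a comparison of exponents. Parabolic balls have volume exponent $7$, while \eqref{L4} has exponent $8$. We write $|X|$ for the measure of $X\subset\MM$ with respect to $dV\,dt$.

\subsection{The parabolic curvature radius}

Fix a small universal $\alpha>0$ such that, under the bound $f_2\leq r^{-2}$, lengths change by a factor less than $2$ in time $2\alpha r^4$. For $p\in\MM$, let $P(p,r)$ be the set swept out by $B_r(p)$ along worldlines, for times $t\geq0$ with $|t-t(p)|<\alpha r^4$. Call $P(p,r)$ \emph{regular} if these worldlines exist for all such times, the set is precompact, and $f_4\leq r^{-2}$ on it. Put
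\[
\bs(p)=\sup\{r\leq1:P(p,r)\text{ is regular}\}.
\]
If $q\in P(p,\bs(p)/2)$, then $P(q,\bs(p)/4)\subset P(p,\bs(p))$. Using this in both directions, we find
\begin{equation}\label{harnack}
\tfrac14\bs(p)\leq\bs\leq4\bs(p)\qquad\text{on }P(p,\bs(p)/2).
\end{equation}
Points where $\bs$ is small stay away from $t=0$, so Lemma \ref{smooth} applies near them.

\begin{lemma}\label{power}
There are $\gamma,s_0>0$ such that if $s\leq s_0$ and $\bs(p)\leq4s$, then $\Vol B_s(p)\leq s^{3+\gamma}$.
\end{lemma}
\begin{proof}
Let $\gamma=a/4$, with $a$ from \eqref{gain}, and let $L=128$. Consider first a metric $g^\delta_t$ with $\Vol B_s(x)\geq s^{3+\gamma}/L$. We claim that, for small $s$,
\begin{equation}\label{static}
f_4\leq(Ls)^{-2}\quad\text{and}\quad\nu\geq cs^{1+\gamma}\qquad\text{on }B_{Ls}(x).
\end{equation}
If the first bound fails, Lemma \ref{pick} gives $y\in B_{3Ls}(x)$ and $\rho\leq Ls$ with $f_4(y)=\rho^{-2}$ and $\sigma(y)\geq\rho/2$. By Lemma \ref{noncoll}(1) and \eqref{cgt}, $\inj(y)\geq cs^\gamma\rho$. Hence $\nu(y)\geq cs^\gamma\rho$. Now \eqref{gain} yields $1\leq C\rho^as^{-2\gamma}\leq Cs^{a/2}$, a contradiction. The second bound follows from the first by the same use of Lemma \ref{noncoll}(1) and \eqref{cgt}.

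Suppose now that $\Vol B_s(p)>s^{3+\gamma}$. The same is then true at $\Psi_i(p)$ for large $i$. Let $B$ be the ball of radius $20s$ about that point. At any time when the metric on $B$ is $2$-bilipschitz to its value at time $t(p)$, we may apply \eqref{static} with $2s$ in place of $s$. By continuity this holds for $|t-t(p)|\leq\alpha(20s)^4$. The lower bound on $\nu$ keeps this region in the image of a fixed compact subset of $\MM$. In the limit we get $\bs(p)\geq10s$.
\end{proof}

\subsection{A covering argument}

\begin{prop}\label{parab}
For every $\tau<\infty$, $\int_0^\tau\int_{M_t}\bs^{-8}<\infty$.
\end{prop}
\begin{proof}
Let $s$ be small. By an \emph{$s$-family} we mean a finite set $S\subset\{s/4\leq\bs\leq4s\}$. Put $X(S)=\bigcup_{p\in S}P(p,s/8)$. Fix a small $\eta>0$, and let
\[
A(s)=\int_0^{\tau+1}\!\int_{\{|\Rm|\geq c_\eta s^{-2}\}}|\Rm|^2,
\]
where $c_\eta>0$ is small enough for the uses below. By \eqref{L4}, $\int_0^1s^{-5}A(s)\,ds<\infty$. We claim that for each $s$-family $S$ in $\{t\leq\tau+\frac12\}$ there is an $\eta s$-family $S'$ with $\#S'\leq\#S$ and
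\begin{equation}\label{cover}
|X(S)|\leq C\eta^{-7}|X(S')|+C_\eta s^4A(s).
\end{equation}
The times of $S'$ will be within $Cs^4$ of those of $S$.

We begin with a general estimate. Let $\beta\leq1/4$. Suppose that for each $p$ in some $S_0\subset S$ we are given a point $q_p$ with $|t(q_p)-t(p)|\leq\alpha\bs(p)^4$. Suppose that $q_p$ lies within $9s$ of the worldline of $p$, and that $\bs(q_p)\geq2\beta s$. Put $Y=\bigcup P(q_p,\beta s)$. Then
\begin{equation}\label{general}
|X(S_0)|\leq C\beta^{-7}|Y|+C\beta^{-4}s^4A(s).
\end{equation}
To see this, let $Z^t\subset M_t$ consist of the positions at time $t$ of those $q_p$ with $|t-t(q_p)|<\alpha(\beta s)^4$. Then $Z^t_{\beta s/2}\subset Y$. Apply Lemma \ref{tube}, and absorb into the left side the part of the integral where $|\Rm|<c_\eta s^{-2}$. After integrating in time,
\[
\int\Vol Z^t_{10s}\,dt\leq C\beta^{-3}|Y|+Cs^4A(s).
\]
The worldline through any point of $X(S_0)$ lies in $Z^t_{10s}$ during a time interval of length $\alpha(\beta s)^4$. This happens within time $Cs^4$, and before the worldline leaves the corresponding $P(p,\bs(p))$, where volume distortion is bounded. So Fubini's theorem gives $\beta^4|X(S_0)|\leq C\int\Vol Z^t_{10s}\,dt$. This proves \eqref{general}.

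Now divide $S$ into two parts. The first consists of the $p$ such that $\bs<\eta s$ somewhere in $P(p,\bs(p))$. This set is connected, so by \eqref{harnack} it contains a point $q_p$ with $\eta s/4\leq\bs(q_p)\leq4\eta s$. Let $S'$ be the set of these points, and use \eqref{general} with $\beta=\eta/8$.

For $p$ in the second part, $\bs\geq\eta s$ on all of $P(p,\bs(p))$. This set is then covered by finitely many regular sets, so it is precompact. By the maximality of $\bs(p)$, its closure contains a point $q$ with $f_4(q)=\bs(p)^{-2}$. Moreover $\bs(q)\geq\eta s/4$. By Lemmas \ref{smooth} and \ref{interp} there is $q_p\in B_{\eta s/16}(q)$ with $|\Rm|(q_p)\geq2c_\eta s^{-2}$. The bounds on $\N\Rm$ and $\partial_t\Rm$ give $|\Rm|\geq c_\eta s^{-2}$ on $P(q_p,\beta s)$ for some $\beta=\beta(\eta)$. For this part $|Y|\leq C_\eta s^4A(s)$ in \eqref{general}. This proves \eqref{cover}.

Iterate \eqref{cover}, obtaining $s_k$-families $S_k$ with $s_k=\eta^ks$. By Lemma \ref{power}, $|X(S_k)|\leq C\,\#S\,s_k^{7+\gamma}$. Choose $\eta$ so that $C\eta^\gamma\leq\frac12$, with $C$ from \eqref{cover}. Then $(C\eta^{-7})^k|X(S_k)|\to0$, and
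\[
s^{-8}|X(S)|\leq C_\eta\sum_{k\geq0}2^{-k}s_k^{-4}A(s_k).
\]
Every compact subset of $\{s/4\leq\bs\leq4s,\ t\leq\tau\}$ lies in some $X(S)$. So the measure of this set obeys the same bound. Integrating against $ds/s$ proves the proposition.
\end{proof}

\subsection{The identities}

\begin{prop}\label{ident}
The spacetime $\MM$ satisfies the identities of Theorem \ref{main}(1).
\end{prop}
\begin{proof}
Fix $\tau$ and work in $\{t\leq\tau\}$. By Proposition \ref{parab}, $|\{\bs<s\}|=o(s^8)$. Choose compact sets $K_s\subset\{\bs\geq s\}$ which exhaust $\{t\leq\tau\}$ as $s\to0$ and whose complements have measure $o(s^8)$. Cover $K_s$ with bounded overlap by parabolic balls of radius comparable to $s$. On each one take a spatial cutoff, transported along worldlines, times a cutoff in time. Combining these gives $\phi$ with values in $[0,1]$, equal to $1$ on $K_s$ and compactly supported in $\{\bs\geq s/4\}$, such that
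\[
s|\N\phi|+s^2|\N^2\phi|+s^4|\partial_t\phi|\leq C .
\]
The first variation formula and \eqref{grad} give
\begin{align*}
\frac d{dt}\int\phi|\Rm|^2&=-\int\phi|\grad\FF|^2+\int\Big(|\Rm|^2\partial_t\phi+\grad\FF*(\N\phi*\N\Rm+\N^2\phi*\Rm)\Big),\\
\frac d{dt}\int\phi&=\frac14\int\phi|\Rm|^2+\int\big(\partial_t\phi+R\Delta\phi\big).
\end{align*}
The terms containing derivatives of $\phi$ are bounded by $Cs^{-8}$, and they vanish almost everywhere on $K_s$. Their spacetime integrals therefore tend to zero. Integrate over $[0,\tau]$ and use dominated convergence.
\end{proof}

\section{Convergence and proofs of the theorems}\label{final}
\subsection{Completeness of critical limits}

\begin{prop}\label{complete}
An admissible manifold with $\grad\FF=-\frac12g$ is complete and has bounded curvature.
\end{prop}
\begin{proof}
By \eqref{kato} with $\psi$ supported in $(-\infty,-3]$, we have $R\geq-3$. Thus $|\grad\FF|$ and $R_-$ become uniformly small when a small scale is rescaled to $1$. We use Proposition \ref{key} twice.

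First, $\sigma\geq c\min\{b,1\}$ for some $c>0$. If not, Lemma \ref{pick} gives peaks $y_i$ of scale $\rho_i\to0$, with $|\Rm|\leq4\rho_i^{-2}$ on precompact balls $B_{L_i\rho_i}(y_i)$, where $L_i\to\infty$. Rescale so that $\rho_i=4$, and let $Z=\{y_i\}$. Then $0<e\to0$. Lemma \ref{peak} and Bishop--Gromov give $\Vol Z_L\leq C(L)e$ for each fixed $L$. This contradicts Proposition \ref{key}.

Second, $v(s)=\Vol\{\sigma\leq s\}$ decays faster than any power of $s$. Fix $\kappa$, take $Z=\{\sigma\leq s\}$, and rescale $s$ to $1$. If $\Vol Z_2\leq\kappa e$, then $\Vol Z_\Lambda\leq C_\kappa e$. For small $s$ this contradicts Proposition \ref{key}, unless $e=0$. Hence, in the original scale, $\int_{\{\sigma\leq s\}}|\Rm|^2\leq\kappa^{-1}s^{-4}v(3s)$ for all small $s$. Lemma \ref{hardy} now gives $v(s)\leq C(\kappa^{-1}+s^8)v(60s)$. As $\kappa$ is arbitrary, the claim follows.

If $b(x)<\infty$, there is a geodesic from $x$ along which $b$ decreases to $0$ at unit speed. Along its final part $\sigma\geq cb$. A chain of $O(\log(1/s))$ applications of Bishop--Gromov along it gives $v(s)\geq s^C$ for small $s$. This is a contradiction. So $b=\infty$ and $\sigma\geq c$.
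\end{proof}

\subsection{Proofs of Theorems}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\MM$ be the spacetime of \S\ref{constr}. Property (1) is Proposition \ref{ident}. For (2), suppose $s\leq r_0$ and $\Vol B_s(p)\geq s^3$. Then $\Vol B_s(\Psi_i(p))\geq s^3/2$ for large $i$, so $\nu(\Psi_i(p))\geq cs$ by Lemma \ref{noncoll}(2). This places $p$ in a compact set depending only on $s$ and $\tau$. Property (3) follows from Proposition \ref{parab}, because $f_k\leq C_k\bs^{-2}$ away from $t=0$ by Lemma \ref{smooth}.

For (4) we use the theorem of Cheeger and Gromov \cite[Theorem 0.1]{CG}. It provides a constant $L$ and, in any complete three-manifold, an open set with an $F$-structure of positive rank. This set contains every $x$ such that $|\Rm|\leq(L\inj(x))^{-2}$ on $B_{L\inj(x)}(x)$.

Consider a point $x$ of $(M,g_t^{\delta_i})$ where $\nu(x)$ is small. By Lemma \ref{noncoll}(2) and \eqref{gain}, $|\Rm|\leq C\nu(x)^{a-2}$ on $B_{2L\nu(x)}(x)$. It follows that $\inj(x)\leq2\nu(x)$, since otherwise $\Vol B_{2\nu(x)}(x)\geq(2\nu(x))^3$. So there is $s>0$, independent of $i$, such that the $F$-structure covers $\{\nu<s\}$. The set $\{\nu\geq s\}$ lies in the image of a fixed compact subset of $M_t$. This proves (4).
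\end{proof}

\begin{proof}[Proof of Theorem \ref{conv}]
For almost every $t$ we have $\int\Delta R=0$, so $\int\tr\grad\FF=-\FF/2$. By Theorem \ref{main}(1) and Cauchy--Schwarz, $V'=\FF/4$ and $\FF'\leq-\FF^2/(12V)$. Hence $V^{1/3}\FF=3(V^{4/3})'$ is nonincreasing. It follows that $t^{-3/4}V(t)\to v$ for some $v\geq0$. Since $V$ is concave, $t^{1/4}\FF(t)\to3v$. For almost every $t$,
\[
\int_{M_t}\Big|\grad\FF+\frac g{2t}\Big|^2=-\FF'-\frac{\FF}{2t}+\frac{3V}{4t^2}.
\]
The right side vanishes when $V=vt^{3/4}$ and $\FF=3vt^{-1/4}$. Let $\MM^j$ be the parabolic rescaling of $\MM$ which takes time $t_j$ to time $1$. We conclude that
\begin{equation}\label{diss}
\int_{1/2}^2\int\Big|\grad\FF+\frac g{2t}\Big|^2\to0\qquad\text{on }\MM^j .
\end{equation}

To take a limit we return to the closed approximations. By \eqref{fatou} and the energy identity, $\limsup_i\FF(g^{\delta_i}_t)=\FF(t)\leq Ct^{-1/4}$. Applying \eqref{slowen} on dyadic time intervals then gives $\limsup_i\Vol(g^{\delta_i}_t)\leq Ct^{3/4}$ for $t\geq1$. Put $g^j_t=t_j^{-1/2}g^{\delta_{i(j)}}_{t_jt}$ for $t\in[\frac12,2]$. If $i(j)$ grows fast enough, these flows have uniformly bounded energy and volume. We can also arrange that, on thick parts, they differ from $\MM^j$ by an amount tending to zero in every $C^k$.

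Define $\nu$ for $g^j$ using this uniform energy bound. By Lemma \ref{nu}, the properties \eqref{slow} still hold, with $\delta$ rescaled. Hence so does Proposition \ref{interior}, with time measured from $\frac12$. As in \S\ref{constr}, a subsequence converges to a spacetime over $(\frac12,2)$, which is also the limit of the $\MM^j$. Let $N$ be its slice at time $1$.

By Lemma \ref{adm}, $N$ is admissible. By \eqref{diss}, it satisfies $\grad\FF=-\frac12g$. So it is complete with bounded curvature, by Proposition \ref{complete}. The metrics $g^j_1$ satisfy \eqref{gain} with a uniform constant, so the proof of Theorem \ref{main}(4) shows that $N$ is a core of $M$. If $N$ is empty, then $M$ has an $F$-structure of positive rank. For orientable $M$ this means that $M$ is a graph manifold.
\end{proof}

\end{document}
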